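# Complete classification of the entire solutions of Δ²u + u⁻ᑫ = 0 in ℝ³ and of the finite-volume solutions of Δ²u = 6e⁴ᵘ in ℝ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $q>1$ we classify all positive solutions of $\Delta^2u+u^{-q}=0$ in $\mathbb R^3$, with no assumption on growth, symmetry or integrability. A solution is determined by its minimum point, its minimum value and its Hessian at infinity, and every positive semidefinite Hessian occurs. The same method classifies all finite-volume conformal metrics of constant positive critical-order $Q$-curvature on $\mathbb R^3$ and $\mathbb R^4$.

## 1. Introduction

We study
$$\Delta^2u+u^{-q}=0,\qquad u>0,\qquad u\in C^4(\mathbb R^3),\tag{1.1}$$
and, for $n\ge3$,
$$(-\Delta)^{n/2}u=(n-1)!\,e^{nu}\ \text{ in }\mathbb R^n,\qquad \operatorname{Vol}(u):=\int e^{nu}<\infty .\tag{1.2}$$
Equation (1.1) with $q=7$ and equation (1.2) with $n=4$ are the constant $Q$-curvature equations for the Paneitz operator in dimensions three and four. For odd $n$, (1.2) is understood as in [H2].

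### Previous results

Equation (1.1) has no solution for $0<q\le1$ [CX]. Its radial solutions are described in [MR, G, DN]. For $q=7$, solutions with exactly linear growth come from the round sphere [CX, X]. Radial symmetry has also been proved under prescribed asymptotics at infinity [GWZ, N].

Answering a question of McKenna and Reichel, Hyder and Wei [HW] constructed non-radial solutions. Their examples have anisotropic quadratic growth for $q>1$, and mixed linear and quadratic growth for $q>7$. They also obtained an asymptotic expansion when $u^{-q}\in L^1$.

For (1.2) with $n=4$, Lin [L] proved that $u$ is a logarithmic potential plus a polynomial of degree at most two, and that $u$ is spherical if the polynomial is constant. For other dimensions see [WX, Ma, JMMX, H2]. Chang and Chen [CC] found non-spherical solutions. Wei and Ye [WY] constructed solutions in $\mathbb R^4$ with any negative definite quadratic part and any volume below $|S^4|$; see also [HM, H1]. The recent paper [LLWY] proves uniqueness for a singular version of (1.2), for solutions whose polynomial is constant.

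To my knowledge, no uniqueness theorem was known for the non-radial solutions of either equation, nor was it known which degenerate quadratic parts occur.

### New results

Let $\mathcal S_n^+$ be the cone of positive semidefinite symmetric $n\times n$ matrices.

**Theorem 1.** *Let $q>1$. Every solution of (1.1) is strictly convex, has a unique minimum point $x_0$, and satisfies $u=\frac12Ax\cdot x+o(|x|^2)$ at infinity for some $A\in\mathcal S_3^+$. The map*
$$u\longmapsto (x_0,\,u(x_0),\,A)$$
*is a bijection from the set of all solutions onto $\mathbb R^3\times(0,\infty)\times\mathcal S^+_3$.*

**Corollary.** *Let $u$ solve (1.1).*

1. *An orthogonal map $O$ preserves $u(x_0+\cdot)$ if and only if $O^TAO=A$. Thus $u$ has three orthogonal planes of symmetry, and it is radial exactly when $A$ is scalar.*
2. *Up to translation and scaling, exactly one solution is $o(|x|^2)$.*
3. *$u^{-q}\in L^1(\mathbb R^3)$ if and only if $\operatorname{rank}A>6-2q$.*

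**Theorem 2.** *For $n=3,4$ consider all solutions of (1.2). For $n\ge5$ consider those with $u=O(|x|^2)$ at infinity. Each has a unique maximum point $x_0$ and satisfies $u=-\frac12Ax\cdot x+o(|x|^2)$ with $A\in\mathcal S_n^+$. The map $u\mapsto(x_0,u(x_0),A)$ is a bijection onto $\mathbb R^n\times\mathbb R\times\mathcal S_n^+$.*

*If $A\ne0$ and $d=\dim\ker A$, the volumes of the solutions with matrix $A$ fill exactly the interval $\big(\frac dn|S^n|,\,|S^n|\big)$.*

The scalar parameter in Theorem 2 is the maximum of $u$. We do not claim that the volume is monotone in it.

### Method

Translation modes often make the linearized operator nonnegative on odd functions. One then wants to show that an even solution of the linear equation vanishing at the origin is zero. Such statements are known for planar second-order problems, by nodal lines [DGP]. They are also known for radial nonlocal problems, by a monotonicity formula [FLS, AL]. Neither argument applies here.

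Section 2 gives an inequality that needs only central symmetry and stability on odd functions. It uses the conditional positive definiteness of $|x|^3$ and $|x|^2\log|x|$, familiar from interpolation theory [Mi]. Sections 3–7 prove Theorem 1, and Section 8 proves Theorem 2.

Throughout, "even" and "odd" refer to $x\mapsto-x$ unless a variable is named.

## 2. The uniqueness inequality

Let $\kappa>0$, and let either $\Gamma=\kappa|x|$ and $b=1$, or $\Gamma=\kappa\log|x|$ and $b=0$. For bounded, compactly supported $\mu$ with $\int\mu=0$, put
$$E(\mu)=-\iint\Gamma(x-y)\mu(x)\mu(y)\,dx\,dy .$$
This is a positive multiple of $\int|\hat\mu|^2|\xi|^{-n-b}d\xi$, so $E\ge0$. For even $\sigma$ put
$$\mathcal K\sigma(x)=\int\Big[\tfrac12\Gamma(x-y)+\tfrac12\Gamma(x+y)-\Gamma(y)\Big]\sigma(y)\,dy .$$

Call a continuous even function $V>0$ **odd-stable** if $E(\mu)\le\int\mu^2/V$ for every bounded, compactly supported, odd $\mu$.

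**Lemma 2.1.** *If $V_1,V_2$ are odd-stable and $V$ is continuous and even with $0<V\le\frac12(V_1+V_2)$, then $V$ is odd-stable.*

*Proof.* Put $\mu_i=\mu V_i/(V_1+V_2)$. Then $E(\mu)\le2E(\mu_1)+2E(\mu_2)\le2\int\mu^2/(V_1+V_2)$. ∎

**Lemma 2.2.** *Let $V$ be odd-stable, and let $w$ be continuous, even and $O(|x|^2)$ at $0$. Put*
$$\sigma=-Vw,\qquad\tau=\sigma/|x|^2,\qquad T_R(\xi)=\int_{B_R}(1-\cos x\cdot\xi)\,\tau(x)\,dx .$$
*Then, with $c>0$ depending only on $n$ and $\Gamma$,*
$$c\int\frac{T_R(\xi)^2}{|\xi|^{n+2+b}}\,d\xi\le\int_{B_R}\tau\,\big[\mathcal K(\sigma1_{B_R})-w\big]\,dx.\tag{2.1}$$

*Proof.* Let $Z(x)=|x|^2\Gamma(x)$ and
$$J=\int_{B_R}\int_{B_R}\big[Z(x-y)-Z(x)-Z(y)\big]\tau(x)\tau(y)\,dx\,dy .$$
The bracket equals
$$|x|^2\big(\Gamma(x-y)-\Gamma(x)\big)+|y|^2\big(\Gamma(x-y)-\Gamma(y)\big)-2\,x\cdot y\,\Gamma(x-y).$$
The functions $x_i\tau1_{B_R}$ are odd, and $\sum_ix_i^2\tau^2/V=-\tau w$. Therefore
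$$J=2\int_{B_R}\tau\,\mathcal K(\sigma1_{B_R})+2\sum_iE(x_i\tau1_{B_R})\le2\int_{B_R}\tau\,\big[\mathcal K(\sigma1_{B_R})-w\big].$$

On the other hand,
$$\int\Big(\cos x\cdot\xi-1+\tfrac12(x\cdot\xi)^21_{|\xi|<1}\Big)\frac{d\xi}{|\xi|^{n+2+b}}=c_1Z(x)+c_2|x|^2,\qquad c_1>0 .$$
For $b=0$ this follows by substituting $\xi=\eta/|x|$. For $b=1$, removing the cutoff adds a multiple of $|x|^2$ and leaves a positive radial function, homogeneous of degree 3. The parallelogram law now gives
$$\int\frac{(1-\cos x\cdot\xi)(1-\cos y\cdot\xi)}{|\xi|^{n+2+b}}\,d\xi=c_1\Big[\tfrac12Z(x+y)+\tfrac12Z(x-y)-Z(x)-Z(y)\Big].$$
Since $\tau$ is even, $c_1J=\int T_R^2|\xi|^{-n-2-b}d\xi$. ∎

We will use the following consequence.

**(U)** *If $\tau\in L^1$ and the right side of (2.1) tends to $0$ as $R\to\infty$, then $w\equiv0$.*

Indeed, Fatou's lemma gives $T_\infty\equiv0$. So $\hat\tau$ is constant, and it vanishes by the Riemann–Lebesgue lemma.

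## 3. Representation and convexity

In Sections 3–7 we take $n=3$, $q>1$ and $\Gamma=|x|/8\pi$, so that $\Delta^2\Gamma=-\delta_0$. Solutions of (1.1) are smooth by elliptic regularity. Put
$$K(x,y)=\frac1{8\pi}\Big(|x-y|-|y|+\frac{x\cdot y}{|y|}\Big),\qquad Kf(x)=\int K(x,y)f(y)\,dy .$$
For even $f$ we have $Kf=\mathcal Kf$. The kernel is convex in $x$, and
$$0\le K\le C\min\{|x|,|x|^2/|y|\},\qquad|\nabla_xK|\le C\min\{1,|x|/|y|\}.\tag{3.1}$$
Suppose $1<\beta<2$ and $\int_{B_r}|f|\le r^{\beta-1}$ for all $r>0$. Dyadic summation then gives
$$\int_{|y|>r}\frac{|f|}{|y|}\le Cr^{\beta-2},\qquad|Kf|\le C|x|^\beta,\qquad|\nabla Kf|\le C|x|^{\beta-1}.\tag{3.2}$$

**Lemma 3.1.** *A solution $u$ of (1.1) has $D^2u>0$ and tends to $+\infty$ at infinity. If its minimum point is the origin and $\rho=u^{-q}$, then*
$$u=u(0)+P+K\rho,\qquad P(x)=\tfrac12Ax\cdot x,\quad A\in\mathcal S_3^+,\quad K\rho=o(|x|^2).\tag{3.3}$$

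*Proof.* By Pizzetti's formula, the mean of $f\in C^4$ over $\partial B_r$ is
$$f(0)+\frac{r^2}6\Delta f(0)+\frac1{24\pi r}\int_{B_r}\frac{(r-|y|)^3}{|y|}\Delta^2f(y)\,dy.\tag{3.4}$$
Apply this to $u>0$, divide by $r^2$ and let $r\to\infty$. We get $\int\rho/|y|<\infty$. Hence $K\rho$ is defined, and it is $o(|x|^2)$ by (3.1) and dominated convergence.

The function $u-K\rho$ is biharmonic. By (3.4), the mean of its absolute value over $B_r$ is $O(r^2)$. Interior estimates show that it is a polynomial of degree at most two. Its Hessian $A$ is semidefinite because $u>0$. Thus
$$D^2u=A+D^2\Gamma*\rho>0.\tag{3.5}$$

If a sublevel set of the convex function $u$ were unbounded, $u$ would be nonincreasing in some direction. It would then be bounded on a half-cylinder, contradicting $\int\rho/|y|<\infty$. So $u\to\infty$. Finally, $K\rho$ and its gradient vanish at $0$, which gives (3.3). ∎

Using translations and the scaling $\lambda^{-4/(q+1)}u(\lambda x)$, we may assume $\min u=u(0)=1$. We call such solutions **normalized**. It remains to show that each $A\in\mathcal S_3^+$ belongs to exactly one normalized solution.

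## 4. Every normalized solution is even

The mass $\int\rho$ may be infinite, and we have no expansion at infinity from which to start moving planes. We compare opposite radii of the level sets instead.

Fix $c\in(0,1)$. For $r,t,R>0$ define
$$D_\pm=\sqrt{r^2+t^2\pm2rtc},\qquad k_\pm(r,t)=D_\mp-t\pm rc,\qquad g_\pm(r,R)=\int_0^Rk_\pm(r,t)\,t^2dt .$$
If $e,\omega$ are unit vectors with $e\cdot\omega=c$, then $k_\pm=8\pi K(re,\pm t\omega)$. Both $k_\pm$ are positive, convex and strictly increasing in $r$.

**Lemma 4.1.** *We have $k_+\ge k_-$ and*
$$R^4(k_+-k_-)(r,R)\le r^2\,\partial_r(g_++g_-)(r,R).$$

*Proof.* Put $S=\frac12(D_++D_-)$, $X=t/S\in(0,1)$ and $Y=r/S$. Then
$$k_++k_-=2(S-t),\qquad k_+-k_-=2rc(1-X)\ge0 .$$
The relation $S^4-(r^2+t^2)S^2+r^2t^2c^2=0$ and homogeneity give
$$Y^2=\frac{1-X^2}{1-c^2X^2}\ge1-X^2,\qquad Y\partial_rS=\frac{1-X^2}{1-c^2X^2Y^2},\qquad\partial_tX=\frac{r\,\partial_rS}{S^2}.$$
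It suffices to prove $\partial_t\big(t^4(k_+-k_-)\big)\le r^2t^2\partial_r(k_++k_-)$ and integrate in $t$. By the formulas above, this inequality is equivalent to
$$4cX(1-c^2X^2Y^2)\le(1+X)(1+cX^2).$$
Use $Y^2\ge1-X^2$ and $c^3\ge c-2(1-c)$. The right side minus the left side is then at least
$$c(1-X)\big[(2X^2+X-1)^2+2X^2\big]+(1-c)(1+X)\big[1-8X^3(1-X)\big].$$
This is positive, since $8X^3(1-X)\le27/32$. ∎

**Lemma 4.2.** *If $0<r<r'$ and $|1/R_+-1/R_-|\le1/r-1/r'$, then*
$$I:=g_-(r',R_+)+g_+(r',R_-)-g_+(r,R_+)-g_-(r,R_-)>0 .$$

*Proof.* The quantity $I$ is strictly increasing in $r'$. If $R_+\le R_-$, it is already nonnegative at $r'=r$, because $k_+\ge k_-$. So assume $R_+>R_-$. Decreasing $r'$, we may assume $1/r-1/r'=1/R_--1/R_+=:\varepsilon_0$.

Let $H(r,t)=r^2t^4\partial_rk_-(r,t)$. It is strictly increasing in $r$. From $\partial_tk_-=-k_-/D_+$ and homogeneity,
$$H=r\,t^3\,(tk_-)\,(1+t/D_+).$$
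The factor $tk_-$ increases with $t$ because $D_+\ge t$, and $t/D_+$ increases with $t$ because $c>0$. So $H$ is also increasing in $t$.

For $0\le\varepsilon\le\varepsilon_0$ define $s,R$ by $1/s=1/r-\varepsilon$ and $1/R=1/R_++\varepsilon$. Let $I(\varepsilon)$ be $I$ with $(r',R_-)$ replaced by $(s,R)$. Then $I(0)=0$ and
$$I'(\varepsilon)=\Big[s^2\partial_r(g_++g_-)-R^4(k_+-k_-)\Big](s,R)+\int_R^{R_+}H(s,t)\frac{dt}{t^2}-\int_r^sH(z,R)\frac{dz}{z^2}.$$
The bracket is nonnegative by Lemma 4.1. For $\varepsilon>0$, the first integral is at least $\varepsilon H(s,R)$ and the second is less than $\varepsilon H(s,R)$. Hence $I(\varepsilon_0)>0$. ∎

**Proposition 4.3.** *Every normalized solution is even.*

*Proof.* For $h>1$ and $e\in S^2$, let $r_h(e)>0$ be defined by $u(r_h(e)e)=h$. Put
$$\phi(h,e)=\frac1{r_h(e)}-\frac1{r_h(-e)} .$$
This function is continuous and tends to $0$ uniformly as $h\to\infty$. By Taylor's formula, it converges uniformly to $\partial_e^3u(0)/(3\partial_e^2u(0))$ as $h\to1$. So $\delta=\sup|\phi|$ is finite. Suppose $\delta>0$.

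Fix $e$. On the set $\{(h,\omega):h>1,\ \omega\in S^2,\ c=\omega\cdot e\in(0,1)\}$ put
$$d\nu=\frac q{8\pi}h^{-q-1}dh\,d\omega,\qquad R_\pm=r_h(\pm\omega).$$
Insert $\rho=q\int_1^\infty1_{\{u<h\}}h^{-q-1}dh$ in (3.3) and use polar coordinates. This gives
$$u(\pm re)=1+P(re)+\int\big[g_\pm(r,R_+)+g_\mp(r,R_-)\big]\,d\nu.\tag{4.1}$$
The same computation for $\partial_e^2\Gamma*\rho$ and $\partial_e^3\Gamma*\rho$ gives
$$\partial_e^2u(0)\ge\int(1-c^2)\frac{R_+^2+R_-^2}2\,d\nu,\qquad\partial_e^3u(0)=3\int c(1-c^2)(R_+-R_-)\,d\nu .$$
Now $|R_+-R_-|\le\delta R_+R_-\le\frac\delta2(R_+^2+R_-^2)$ and $c<1$. Hence $|\partial_e^3u(0)|<3\delta\,\partial_e^2u(0)$ for every $e$.

The supremum $\delta$ is therefore attained at some $h\in(1,\infty)$. So there are $e$ and $r<r'$ with $u(re)=u(-r'e)$ and $1/r-1/r'=\delta$. But (4.1) and Lemma 4.2 give $u(-r'e)>u(re)$, a contradiction. Thus $\delta=0$. ∎

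## 5. Odd stability

**Proposition 5.1.** *If $u$ is a normalized solution, then $V=qu^{-q-1}$ is odd-stable, and*
$$\int_{r<|x|<2r}V\le C/r\qquad(r>0).\tag{5.1}$$

*Proof.* For odd $\psi\in C_c^\infty(\mathbb R^3)$ put $\eta=(D^2u)^{-1}\nabla\psi$. We show that
$$\int V\psi^2\le\int\rho\,\eta\cdot\nabla\psi\le\int|\Delta\psi|^2.\tag{5.2}$$

*The first inequality.* This is of Brascamp–Lieb type [BL]. We prove it on each sublevel set by a Neumann problem, in the spirit of [KM]. Let $\Omega=\{u<h\}$ with $h>1$. Since $u$ is even, $\int_{\partial\Omega}\psi/|\nabla u|=0$. So there is a harmonic $\varphi\in C^\infty(\overline\Omega)$ with $\nabla\varphi\cdot\nabla u=\psi$ on $\partial\Omega$.

Put $B=\int_{\partial\Omega}\psi^2/|\nabla u|$. Green's formula gives $B=\int_\Omega\nabla\psi\cdot\nabla\varphi$, and also
$$B=\int_\Omega\nabla(\nabla\varphi\cdot\nabla u)\cdot\nabla\varphi=\int_\Omega D^2u\,\nabla\varphi\cdot\nabla\varphi+\int_\Omega(h-u)|D^2\varphi|^2 .$$
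By Cauchy–Schwarz, $B^2\le B\int_\Omega\eta\cdot\nabla\psi$, so $B\le\int_\Omega\eta\cdot\nabla\psi$. Integrate against $qh^{-q-1}dh$ and use the coarea formula.

*The second inequality.* We have $E(\mu)=\|(-\Delta)^{-1}\mu\|_2^2$, and $\Delta C_c^\infty$ is dense in $L^2$. Hence
$$E(\mu)^{1/2}=\sup\Big\{\int\mu\zeta:\ \zeta\in C_c^\infty,\ \|\Delta\zeta\|_2\le1\Big\}.\tag{5.3}$$
Let $\mu=-\operatorname{div}(\rho\eta)$ and $J=\int\rho\,\eta\cdot\nabla\psi=\int\mu\psi$. Using $D^2\Gamma\ge0$ and (3.5),
$$E(\mu)=\iint D^2\Gamma(x-y)\,\eta(x)\cdot\eta(y)\,\rho(x)\rho(y)\le\int\rho\,(D^2\Gamma*\rho)\,\eta\cdot\eta\le J .$$
Thus $J\le J^{1/2}\|\Delta\psi\|_2$, which completes (5.2).

For odd $\mu$, the supremum in (5.3) may be taken over odd $\zeta$. Odd stability then follows from (5.2) and Cauchy–Schwarz. For (5.1), test (5.2) with $x_i\chi(|x|/r)$, where $\chi$ is a cutoff equal to 1 on $[0,2]$, and sum over $i$. ∎

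## 6. Growth estimates

Let $N=\ker A$, $d=\dim N$ and $\ell=3-d$. Write $x=(x',x'')\in N\times N^\perp$. Put
$$p=q-\frac\ell2,\qquad\alpha=\frac{d+1}{p+1}\ \text{ if }d\ge1,\qquad\alpha=4-2q\ \text{ if }d=0 .$$
In all cases $\alpha<2$, and $\alpha<1$ exactly when $\ell>6-2q$. If $d\ge1$, then $p>0$.

**Lemma 6.1.** *Let $u$ be a normalized solution and $D=\mathbb R^3$. Alternatively, let $D$ be a ball centred at $0$ and let $u$ be an even solution of $u=1+P+K(u^{-q}1_D)$. Put $\rho=u^{-q}1_D$. For $\beta\in(1,2)$ with $\beta\ge\alpha$,*
$$\int_{B_r}\rho\le Cr^{\beta-1},\qquad K\rho\le C|x|^\beta,\tag{6.1}$$
*with $C$ independent of $D$. If $\alpha<1$, then $\rho\in L^1$. If $D=\mathbb R^3$, $d\ge1$ and $\alpha>1$, then*
$$C^{-1}(1+|x''|^2+|x|^\alpha)\le u\le C(1+|x''|^2+|x|^\alpha).\tag{6.2}$$

*Proof.* For $d=0$ use $\rho\le C(1+|x|)^{-2q}$ and (3.2). Let $d\ge1$.

The set $\Omega_h=\{u<h\}\cap D$ is bounded, convex and symmetric. Choose $x\in\overline{\Omega_h}$ of maximal norm $L_h$. For $y\in\frac12\Omega_h$,
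$$\tfrac12K(x,y)+\tfrac12K(x,-y)\ge\frac{|x|-|y|}{8\pi}\ge\frac{L_h}{16\pi}.$$
Since $h\ge K\rho(x)$, we obtain
$$L_h|\Omega_h|\le128\pi\,h^{q+1}.\tag{6.3}$$

On $\Omega_h$ we have $|x''|\le C\sqrt h$, so $|\Omega_h|\le CL_h^dh^{\ell/2}$. With (6.3) this yields $|\Omega_h|\le Ch^{\ell/2+d/\alpha}$. Hence
$$\int_{B_r}\rho=q\int_1^\infty|\Omega_h\cap B_r|\,h^{-q-1}dh\le C\int_1^\infty\min\{h^{d/\alpha},r^d\}\,h^{-p-1}dh .$$
Note that $d/\alpha-p=1-1/\alpha$. For $r\ge1$ the last integral is therefore $O(r^{\alpha-1})$, $O(1+\log r)$ or $O(1)$, according as $\alpha>1$, $\alpha=1$ or $\alpha<1$. For $r\le1$ use $\rho\le1$. With (3.2), this proves (6.1) and the integrability claim.

If $\alpha>1$, (6.1) gives the upper bound in (6.2). That bound implies $|\Omega_h|\ge C^{-1}h^{\ell/2+d/\alpha}$ for large $h$. Then (6.3) gives $L_h\le Ch^{1/\alpha}$. Together with $u\ge1+P$, this is the lower bound. ∎

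Now let $u_1,u_2$ be normalized solutions with the same $A$. Put
$$w=u_1-u_2,\qquad V=q\int_0^1\big(su_1+(1-s)u_2\big)^{-q-1}ds,\qquad\sigma=u_1^{-q}-u_2^{-q}=-Vw .$$
Then $w=K\sigma$ is even and $O(|x|^2)$ at $0$. By convexity, $V\le\frac q2(u_1^{-q-1}+u_2^{-q-1})$. So $V$ is odd-stable by Lemma 2.1, and it satisfies (5.1).

**Lemma 6.2.** $|w|\le C|x|^{3/2}$.

*Proof.* If $\alpha\le3/2$, this follows from (6.1). Assume $\alpha>3/2$. We know that $|w|\le C|x|^\alpha$ and $|w|\le K(V|w|)$.

**Case $d=0$.** Here $V\le C(1+|x|)^{-2q-2}$. By (3.2), a bound $|w|\le C|x|^\beta$ with $3/2<\beta<2$ improves to the exponent $\max\{3/2,\beta-2(q-1)\}$. Iterate.

**Case $d=3$.** Here $A=0$ and $q<5/3$. We first show that each $u=u_i$ is radial. By (6.2), $\Lambda=\sup_{|x|=|\tilde x|}u(x)/u(\tilde x)$ is finite. Put $L=\Lambda^q$.

We use Favard's inequality [F]: if $k\ge0$ is continuous and concave on an interval with mean 1, and $\Psi$ is convex, then the mean of $\Psi(k)$ is at most $\frac12\int_0^2\Psi$.

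For $x\neq0$ and $t>0$, the function $K(x,t\omega)$ is nonnegative and concave in $\omega\cdot x/|x|$. This variable is uniformly distributed on $[-1,1]$ when $\omega$ is uniform on $S^2$. Let $k(\omega)$ be $K(x,t\omega)$ divided by its mean, and write $\langle\cdot\rangle$ for means over $S^2$. If $1\le g\le L$ and $\theta=2\sqrt L/(1+\sqrt L)$, then
$$\langle(k-\theta)g\rangle\le\big\langle L(k-\theta)_+-(\theta-k)_+\big\rangle\le\tfrac14\big(L(2-\theta)^2-\theta^2\big)=0 .$$
In the same way $\langle(\theta/\sqrt L-k)g\rangle\le0$. So $\langle kg\rangle/\langle g\rangle\in[\theta/\sqrt L,\theta]$.

Apply this with $g(\omega)=\rho(t\omega)/\min_{\partial B_t}\rho$ and integrate in $t$. We get $K\rho(x)\le\sqrt L\,K\rho(\tilde x)$ whenever $|x|=|\tilde x|$. Hence $\Lambda\le\Lambda^{q/2}$, and $\Lambda=1$.

Thus $w$ is radial, with $w(0)=0$ and $\Delta^2w=Vw$. Formula (3.4) is then a linear Volterra equation with nonnegative kernel. It gives $w=\Delta w(0)\,W$ with $W(r)\ge r^2/6$. Since $w=o(r^2)$, we conclude $w=0$.

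**Case $d\in\{1,2\}$.** Here $0<p<1$. For $1<\beta<2$ and a unit vector $e\in N$, put
$$m(\beta)=\int_NK(e,y')\,|y'|^{\beta-d-1}dy' .$$
Define $\gamma$ by $\int_{N^\perp}(s+P(z))^{-q}dz=\gamma s^{-p}$ for $s>0$.

*Step 1: the blow-down.* For $u=u_i$ let $v_R(x)=R^{-\alpha}K\rho(Rx)$. By (3.2), every sequence $R\to\infty$ has a subsequence along which $v_R\to f$ locally uniformly. By (6.2), $f$ is comparable to $|x|^\alpha$ on $N$.

Substitute $y=(Ry',R^{\alpha/2}z)$, and write $y_R=y/R$, which tends to $(y',0)$. Then
$$v_R(x)=\iint K(x,y_R)\big[R^{-\alpha}+P(z)+v_R(y_R)\big]^{-q}dz\,dy' .$$
By (6.2), the bracket is at least $C^{-1}(|z|^2+|y_R|^\alpha)$. For fixed $x$, the integrand is thus dominated by the integrable function $C\min\{1,|y'|^{-1}\}(|z|^2+|y'|^\alpha)^{-q}$. So
$$f(x)=\gamma\int_NK(x,y')f(y')^{-p}dy' .$$

On $N$ this equation is also solved by $f_0=c_0|x|^\alpha$, where $c_0^{p+1}=\gamma m(\alpha)$. The finite number $\Lambda=\sup_{N\setminus\{0\}}\max\{f/f_0,f_0/f\}$ satisfies $\Lambda\le\Lambda^p$. Hence $f=f_0$ on $N$, for both solutions and every subsequence.

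*Step 2: we have $p\,m(\beta)<m(\alpha)$ for $\beta\in\{\alpha,3/2\}$.* For $\beta=\alpha$ this says $p<1$.

If $d=1$, then $m(\beta)=1/(4\pi\beta(\beta-1))$. So $p\,m(3/2)/m(\alpha)=\frac43(2-\alpha)(\alpha-1)<1$.

If $d=2$, apply the planar Laplacian to $m(\beta)|x|^\beta=\int_NK(x,y')|y'|^{\beta-3}dy'$. This gives
$$\beta^2m(\beta)=\frac1{8\pi}\int_{\mathbb R^2}\frac{|y'|^{\beta-3}}{|e-y'|}\,dy' .$$
The right side is convex in $\beta$. By inversion it is invariant under $\beta\mapsto3-\beta$, so it is smallest at $3/2$. Therefore $p\,m(3/2)/m(\alpha)\le\frac49p\alpha^2=\frac49\alpha(3-\alpha)<1$.

*Step 3: barriers.* For $\beta\in\{\alpha,3/2\}$ and $B\ge1$ let $W_\beta=|x'|^\beta+B|x''|^\beta$. The substitution of Step 1 gives, uniformly in $e\in S^2$,
$$R^{-\beta}K(VW_\beta)(Re)\longrightarrow\Psi_\beta(e):=\frac p{m(\alpha)}\int_NK(e,y')|y'|^{\beta-d-1}dy' .$$
Here we used $q\int(s+P(z))^{-q-1}dz=p\gamma s^{-p-1}$. An integrable majorant is $C\min\{1,|y'|^{-1}\}(|z|^2+|y'|^\alpha)^{-q-1+\beta/\alpha}$.

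The function $\Psi_\beta$ is continuous and independent of $B$. By Step 2 it is less than 1 on $N\cap S^2$. Fix $B$ so large that $\Psi_\beta<W_\beta$ on $S^2$ for both exponents. Then there are $\theta<1$ and $R_0$ with
$$K(VW_\beta)\le\theta W_\beta\qquad\text{for }|x|\ge R_0 .$$

Choose $C_1$ with $|w|\le C_1W_{3/2}$ on $B_{R_0}$. The bound $|w|\le C_1W_{3/2}+sW_\alpha$ holds on $\mathbb R^3$ for some $s\geq0$. Because $|w|\le K(V|w|)$, it then holds with $\theta s$ in place of $s$. Iterating gives $|w|\le C_1W_{3/2}$. ∎

## 7. Proof of Theorem 1

**Uniqueness.** Keep the notation above. Lemma 6.2 and (5.1) give $\int_{B_r}|\sigma|\le Cr^{1/2}$ for all $r$. The function $\tau=\sigma/|x|^2$ is bounded near $0$, so it is integrable. Since $w=K\sigma$, (3.1) and (3.2) bound the absolute value of the right side of (2.1) by
$$C\int_{B_R}|\sigma|\int_{|y|>R}\frac{|\sigma|}{|y|}\le CR^{-1/2}\int_{B_R}|\sigma|.\tag{7.1}$$
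This is bounded in $R$. By Fatou's lemma, $F=T_\infty/|\xi|^3$ lies in $L^2(\mathbb R^3)$. We use this to show that (7.1) tends to zero.

Put $\sigma^R(x)=R^{5/2}\sigma(Rx)$. Then
$$\int_{B_r}|\sigma^R|\le Cr^{1/2},\qquad K\sigma^R(x)=R^{-3/2}w(Rx).$$
An even $\varphi\in C_c^\infty(\mathbb R^3\setminus\{0\})$ can be written as $\int a(\xi)(1-\cos x\cdot\xi)\,d\xi$ with $a$ a Schwartz function. Hence
$$\int\varphi\,\frac{\sigma^R}{|x|^2}=\int a(\xi)|\xi|^3\,R^{-3/2}F(\xi/R)\,d\xi\longrightarrow0,$$
because $R^{-3/2}F(\cdot/R)\to0$ weakly in $L^2$. So the even, locally uniformly bounded measures $\sigma^R$ tend weakly to $0$ on $\mathbb R^3\setminus\{0\}$.

For $|x|=1$, the regions $|y|<\varepsilon$ and $|y|>1/\varepsilon$ contribute $O(\varepsilon^{1/2})$ to $K\sigma^R(x)$, uniformly in $R$. Thus $K\sigma^R\to0$ on $S^2$. The convergence is uniform by the gradient bound in (3.2).

This means $w=o(|x|^{3/2})$. By (5.1), $\int_{B_R}|\sigma|=o(R^{1/2})$. So (7.1) tends to $0$, and (U) gives $u_1=u_2$.

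**Existence.** Fix $A\in\mathcal S_3^+$. The map $v\mapsto K\big((1+P+v)^{-q}1_{B_j}\big)$ is continuous on the cone of even nonnegative functions in $C(\overline{B_j})$. It preserves this cone, and its image is bounded in $C^1$. By Schauder's theorem it has a fixed point $v_j$, which the same formula extends to $\mathbb R^3$.

Apply Lemma 6.1 with $\beta=\max\{\alpha,3/2\}$, together with (3.2). The $v_j$ are bounded in $C^1_{\rm loc}$, and the tails of their defining integrals are uniformly small. So a subsequence converges to a function $v$ with $v=K\big((1+P+v)^{-q}\big)$ and $0\le v\le C|x|^\beta$. Then $u=1+P+v$ is a normalized solution with matrix $A$. ∎

**Proof of the Corollary.** Parts 1 and 2 follow from the bijection. For part 3, if $\ell>6-2q$, then $\rho\in L^1$ by Lemma 6.1. Conversely, if $\rho\in L^1$, then (3.1) gives $u\le C(1+|x'|+|x''|^2)$. Integrability of $u^{-q}$ then forces $q>d+\ell/2$, that is, $\ell>6-2q$. ∎

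## 8. Proof of Theorem 2

We use the following structure theorem. It is due to [L] for $n=4$, [Ma] for even $n$, [JMMX] for $n=3$, and [H2] for odd $n$.

> Every solution of (1.2) is smooth and equals
> $$\frac2{|S^n|}\int\log\frac{1+|y|}{|x-y|}\,e^{nu(y)}dy$$
> plus a polynomial that is bounded above and has degree at most $n-1$. The integral term is $-\big(2\operatorname{Vol}(u)/|S^n|+o(1)\big)\log|x|$ at infinity.

The polynomial has even degree, so under our hypotheses its degree is at most two. Put
$$U=-nu,\qquad\rho=e^{-U},\qquad M=\int\rho,\qquad\kappa=\frac{2n}{|S^n|},\qquad\Gamma=\kappa\log|x| .$$
After a rigid motion,
$$U=P+v,\qquad P=\tfrac12\sum_ia_ix_i^2,\qquad\nabla v=\nabla\Gamma*\rho,$$
where the $a_i\ge0$ are the eigenvalues of $nA$. Moreover,
$$\rho\le C_\varepsilon\,e^{-P}(1+|x|)^{-\kappa M+\varepsilon}\qquad(\varepsilon>0).\tag{8.1}$$
In particular $\rho$ and $\nabla v$ are bounded.

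### Step 1. Pohozaev identities

Let $X=x_i\chi(|x|/R)$, with $\chi$ a nonincreasing cutoff equal to 1 near $0$. In the identity $\int\rho\,\partial_iX=\int\rho X\partial_iU$, symmetrize the double integral in $x$ and $y$. The functions $X$ are uniformly Lipschitz. Dominated and monotone convergence give, as $R\to\infty$,
$$M=a_i\int x_i^2\rho+\frac\kappa2I_i,\qquad I_i=\iint\frac{(x_i-y_i)^2}{|x-y|^2}\rho(x)\rho(y)>0.\tag{8.2}$$
Note that $\sum_iI_i=M^2$. Summing (8.2) over all $i$, and separately over those with $a_i=0$, we get
$$\frac{nM}{|S^n|}=n-\frac2M\int P\rho=d+\frac\kappa{2M}\sum_{a_i>0}I_i.\tag{8.3}$$
So $M=|S^n|$ if $A=0$, and $\frac dn|S^n|<M<|S^n|$ otherwise. In particular $\kappa M\ge2d$, and (8.1) gives
$$g:=(1+|x|)^{1/2}\rho\in L^1\cap L^\infty.\tag{8.4}$$

### Step 2. Symmetry

We use moving planes in integral form [CLO], giving details because $A$ may be degenerate. Let $H_\lambda=\{x_1>\lambda\}$, let $x^\lambda$ be the reflection of $x$ in $\partial H_\lambda$, and put $\tilde x=x_1-\lambda$. On $H_\lambda$, the function $w_\lambda(x)=U(x)-U(x^\lambda)$ satisfies
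$$w_\lambda(x)=2a_1\lambda\tilde x+\int_{H_\lambda}G_\lambda(x,y)\big(\rho(y^\lambda)-\rho(y)\big)dy,\qquad G_\lambda=\kappa\log\frac{|x^\lambda-y|}{|x-y|}>0.\tag{8.5}$$

Call $\lambda$ admissible if $a_1\lambda\ge0$. For such $\lambda$, the negative part $w_\lambda^-$ satisfies $\sup w_\lambda^-/\tilde x\le2\|\nabla v\|_\infty$. With $N_\lambda=\{x\in H_\lambda:w_\lambda<0\}$, we also have
$$w^-_\lambda(x)\le\int_{N_\lambda}G_\lambda(x,y)\rho(y)w_\lambda^-(y)\,dy .$$
Now $G_\lambda\le\kappa\log(1+2\tilde x/|x-y|)$. Treating $\tilde x\le\tilde y/2$ and $\tilde x>\tilde y/2$ separately, we find
$$G_\lambda(x,y)\,\tilde y/\tilde x\le C\big(1+\tilde y^{1/2}|x-y|^{-1/2}\big).$$
If $N_\lambda\ne\emptyset$, take the supremum of $w_\lambda^-/\tilde x$ and use (8.4). This gives
$$1\le C\sup_x\int_{N_\lambda}g(y)\big(1+|x-y|^{-1/2}\big)dy\le C\Big(\int_{N_\lambda}g\Big)^{1/2},\tag{8.6}$$
with $C$ uniform for $\lambda$ bounded below.

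Thus $N_\lambda=\emptyset$ for large $\lambda$. Let $\lambda_0$ be the infimum of the admissible $\lambda$ such that $w_{\lambda'}\ge0$ for all $\lambda'\ge\lambda$. It is finite, since an integrable $\rho>0$ cannot be monotone in $x_1$. By (8.5) there are two possibilities.

* $w_{\lambda_0}\equiv0$. Then $a_1\lambda_0=0$.
* $w_{\lambda_0}>0$. Then $\int_{N_\lambda}g\to0$ as $\lambda\to\lambda_0$. By (8.6), no $\lambda<\lambda_0$ can be admissible, so $a_1>0$ and $\lambda_0=0$.

If $a_1=0$, then $U$ is symmetric about $x_1=\lambda_0$, and we translate so that $\lambda_0=0$. If $a_1>0$, then $\lambda_0=0$, and the same argument from the other side gives $w_0\equiv0$.

Doing this in every variable, we find that $U$ is even in each $x_i$ and nondecreasing in each $|x_i|$.

### Step 3. The function $\rho$ is odd-stable

Divide (8.5) by $2\lambda$ and let $\lambda\downarrow0$. By Fatou's lemma, $h=\partial_1U\geq0$ satisfies
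$$h(x)\ge\int_{H_0}G_0(x,y)\rho(y)h(y)\,dy\qquad\text{on }H_0 .$$
Since $h\not\equiv0$, it is positive on $H_0$. The same holds in every variable, so the origin is the unique maximum point of $u$.

If $\mu$ is odd in $x_1$, the Schur test with weight $\rho h$ gives
$$E(\mu)=2\int_{H_0}\int_{H_0}G_0\,\mu(x)\mu(y)\le2\int_{H_0}\frac{\mu(x)^2}{\rho(x)h(x)}\int_{H_0}G_0\,\rho h\,dy\,dx\le\int\frac{\mu^2}\rho .$$
Again the same holds in every variable.

Split a general odd $\mu$ according to its parity in each coordinate. Every nonzero component is odd in some variable. The components are orthogonal both for $E$ and for $\int\mu^2/\rho$. Hence $\rho$ is odd-stable.

### Step 4. Uniqueness

The scaling $u(\lambda x)+\log\lambda$ preserves the volume and multiplies $A$ by $\lambda^2$. So we may normalize $U(0)=0$. Then
$$U=P+\mathcal K(e^{-U}).\tag{8.7}$$

Let $U_1,U_2$ be normalized solutions with the same $P$. Put $w=U_1-U_2$ and $V=\int_0^1e^{-sU_1-(1-s)U_2}ds$. Then $V\le\frac12(\rho_1+\rho_2)$ is odd-stable, $\sigma=-Vw=\rho_1-\rho_2$, and $w=\mathcal K\sigma$. The function $w$ is smooth and even, and it vanishes at $0$.

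For $|y|\ge1$,
$$|\Gamma(x-y)-\Gamma(y)|\le C|x-y|^{-1/2}+C(1+|x|)^{1/2}(1+|y|)^{1/2}.$$
By (8.4), this bound is integrable against $|\tau(x)||\sigma(y)|$. The right side of (2.1) equals $-\int_{B_R}\tau\,\mathcal K(\sigma1_{B_R^c})$, so it tends to $0$. By (U), $U_1=U_2$.

### Step 5. Existence

Let $\mathcal M$ be the cone of continuous functions that vanish at $0$, are even in each variable, and are nondecreasing in each $|x_i|$. Such functions are nonnegative. The reflection formula behind (8.5), applied with $\lambda\ge0$, shows the following.

$(*)$ *If $0\le f\in L^1\cap L^\infty$ is even in each variable and nonincreasing in each $|x_i|$, then $\mathcal Kf\in\mathcal M$.*

Suppose first that $A$ is positive definite. Consider the $v\in\mathcal M$ with Lipschitz constant at most $\sup(|\nabla\Gamma|*e^{-P})$. They form a convex set, compact for locally uniform convergence. By $(*)$, the continuous map $v\mapsto\mathcal K(e^{-P-v})$ preserves this set. The Schauder–Tychonoff theorem gives a solution of (8.7).

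The function $u=-U/n$ then solves (1.2). Indeed, $(-\Delta)^{n/2}\log\frac1{|x|}=\frac12(n-1)!\,|S^n|\,\delta_0$, and $(-\Delta)^{n/2}P=0$ for $n\ge3$.

Next let $A_j\to A$, and let $U_j$ be normalized solutions with matrices $A_j$. Then $\rho_j\le1$ and $\int\rho_j\le|S^n|$, so the $v_j$ are uniformly Lipschitz. The kernel of $\mathcal K$ tends to $0$ as $|y|\to\infty$, locally uniformly in $x$. Hence a subsequence converges locally uniformly to a finite-volume solution of (8.7) with matrix $A$.

Taking $A_j=A+I/j$ proves existence for every $A\in\mathcal S_n^+$. By uniqueness, the normalized solution also depends continuously on $A$, locally uniformly in $x$.

### Step 6. The range of the volume

Fix $A\ne0$. Let $M(t)$ and $\rho_t$ be the volume and density of the normalized solution with matrix $tA$. By scaling, the volumes in question are the values $M(t)$, $t>0$. By (8.3), they lie in the stated interval.

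*The function $M$ is continuous.* Let $t_j\to t>0$. Choose $s>0$ and $d'$ with $\kappa\int(\rho_t-s)_+>d'>d$. By monotonicity and locally uniform convergence, the functions $f_j=(\rho_{t_j}-s)_+$ are supported in a fixed ball for large $j$, and they converge uniformly. Applying $(*)$ to $\min\{\rho_{t_j},s\}$ gives, for large $j$,
$$\mathcal K\rho_{t_j}\ge\mathcal Kf_j\ge d'\log(1+|x|)-C .$$
Thus $\rho_{t_j}\le Ce^{-tP/2}(1+|x|)^{-d'}$, which is integrable. So $M(t_j)\to M(t)$.

*The limit $t\to0$.* Fatou's lemma and the bound $M\le|S^n|$ give $M(t)\to|S^n|$.

*The limit $t\to\infty$.* Let $a_i>0$, and split $I_i$ at $|x-y|=1$. Using $\rho_t\le e^{-tP}$, evenness and (8.2),
$$\frac{I_i}{M(t)}\le\sup_x\int_{B_1(x)}e^{-tP}+2\int x_i^2\rho_t\le Ct^{-1/2}+\frac{2|S^n|}{ta_i}\longrightarrow0 .$$
By (8.3), $M(t)\to\frac dn|S^n|$. The intermediate value theorem completes the proof. ∎
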